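# Every root of the Alexander polynomial gives irreducible deformations

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that the diagonal representation of a knot group sending a meridian to diag(λ, λ⁻¹) is a limit of irreducible SL₂(ℂ)-representations if and only if λ² is a root of the Alexander polynomial. Sufficiency was known for simple roots and for certain roots on the unit circle. More generally, a diagonal SLₙ(ℂ)-representation with distinct eigenvalues λ₁,…,λₙ is a limit of irreducible representations if and only if the graph joining i to j when Δ(λᵢ/λⱼ) = 0 is connected. We prove a similar criterion for sums of irreducible representations.

## 1. Introduction

Let $K$ be a knot in an integral homology sphere, with group $\Gamma$, abelianization $\varphi:\Gamma\to\mathbb Z$ and Alexander polynomial $\Delta_K$. For $D=\operatorname{diag}(\lambda_1,\dots,\lambda_n)\in \mathrm{SL}_n(\mathbb C)$ put $\rho_D(\gamma)=D^{\varphi(\gamma)}$. When is $\rho_D$ a limit of irreducible representations?

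### Previous results

For $D=\operatorname{diag}(\lambda,\lambda^{-1})$ the condition $\Delta_K(\lambda^2)=0$ is necessary. This goes back to Burde [Bu] and de Rham [dR]. The following partial converses are known.

- Frohman and Klassen [FK] treated simple roots on the unit circle, using SU(2)-representations. They asked what happens at multiple roots.
- Herald [He] and Heusener–Kroll [HK] treated roots on the unit circle at which the signature function jumps. Liu [Li] recently obtained $\mathrm{SL}_2(\mathbb R)$-deformations when there is a root of odd order on the unit circle.
- Heusener, Porti and Suárez [HPS] treated all simple roots; see also [Sh, HP1].

In higher rank, Ben Abdelghani and Heusener [BH2], following Heusener–Medjerab [HM], deform $\rho_D$ when the $\lambda_i$ are distinct, each $\lambda_i/\lambda_{i+1}$ is a simple root, and $\Delta_K(\lambda_i/\lambda_j)\neq0$ for $|i-j|\ge2$. Heusener and Porti [HP2] deform a sum of two irreducible representations at a simple root of a twisted Alexander polynomial. Certain multiple roots are used in [BHJ, BH1], in rank at least 3 and with repeated eigenvalues.

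These criteria leave the converse open already for $\mathrm{SL}_2(\mathbb C)$. They cover no multiple root off the unit circle. For a slice knot they cover no root on the unit circle.

### New results

**Theorem A.** *Let $\lambda\in\mathbb C^*$ and $D=\operatorname{diag}(\lambda,\lambda^{-1})$. Then $\rho_D$ is a limit of irreducible $\mathrm{SL}_2(\mathbb C)$-representations if and only if $\Delta_K(\lambda^2)=0$.*

**Theorem B.** *Let $n\ge 2$ and let $D\in\mathrm{SL}_n(\mathbb C)$ have distinct diagonal entries $\lambda_1,\dots,\lambda_n$. Then $\rho_D$ is a limit of irreducible $\mathrm{SL}_n(\mathbb C)$-representations if and only if the graph on $\{1,\dots,n\}$ joining $i$ and $j$ when $\Delta_K(\lambda_i/\lambda_j)=0$ is connected.*

There is no hypothesis on multiplicities, on the structure of the Alexander module, or on the shape of the graph.

Both theorems follow from a more general one. Let $M$ be a compact connected orientable 3-manifold whose boundary is a torus. Let $\Gamma=\pi_1M$ and let $\varphi:\Gamma\to\mathbb Z$ be onto. Let $\rho=\rho_1\oplus\dots\oplus\rho_k$, where $k\ge2$ and each $\rho_i:\Gamma\to\mathrm{GL}_{n_i}(\mathbb C)$ is irreducible. Put $n=\sum n_i$ and $\mathfrak g_{ij}=\operatorname{Hom}_{\mathbb C}(\rho_j,\rho_i)$. Assume:

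- **(H1)** $\dim H^1(\Gamma;\mathfrak g_{ii})=n_i$ for each $i$.
- **(H2)** For some primitive $\mu\in\pi_1\partial M$, the matrices $\rho_i(\mu)$ have pairwise disjoint spectra.
- **(H3)** For $i\ne j$, $H^1(\Gamma;\mathfrak g_{ij}\otimes\alpha^\varphi)=0$ for all but finitely many $\alpha\in\mathbb C^*$.

For knots, (H1) is the infinitesimal regularity assumed in [HP2], and (H3) says that the twisted Alexander polynomials are not identically zero. Let $\mathcal G(\rho)$ be the graph on $\{1,\dots,k\}$ joining $i\neq j$ when $H^1(\Gamma;\mathfrak g_{ij})\ne0$. We will see that this condition is symmetric.

**Theorem C.** *Under (H1)–(H3), $\rho$ is a limit of irreducible $\mathrm{GL}_n(\mathbb C)$-representations if and only if $\mathcal G(\rho)$ is connected. If $\det\rho=1$, they can be taken in $\mathrm{SL}_n(\mathbb C)$.*

For $k=2$ this removes the simple root hypothesis of [HP2] whenever (H2) holds; that paper does not assume (H2). All our results concern complex representations. We make no claim about real forms, or about smoothness of the new components.

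### Method

We adapt the approach of Huang [Hu] to Galois representations with several Jordan–Hölder factors, which builds on Bellaïche–Chenevier [BC]. There a deformation is viewed as a generalized matrix algebra whose off-diagonal entries are controlled by Ext groups. Reducibility is measured by products of these entries around cycles. Self-duality, together with one-dimensional Ext groups along a chain, makes the reducibility ideal principal. In this language, the necessity in Theorem C is an analogue of Bellaïche's generalized Ribet lemma [Be], and the sufficiency is its converse.

Here the duality comes from the 3-manifold. It lets us write the deformation equations as a torus-invariant 1-form that vanishes along orbits (§4). Our Ext groups can have any dimension. However, we can perturb the equations so that at one point their linearization has one-dimensional kernels along a spanning tree, and the relevant reducibility ideals are principal there (§3). A residue argument (§2) then produces irreducible solutions whose size is independent of the perturbation. These survive when the perturbation is removed.

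## 2. A covering lemma

The following is a holomorphic relative of the Knaster–Kuratowski–Mazurkiewicz lemma.

**Lemma 2.1.** *Let $\Omega\subset\mathbb C^N$ be convex and open, and let $Z\subset\Omega$ be a closed analytic subset. Let $f=(f_1,\dots,f_d):\Omega\to[0,\kappa)^d$, where each $f_j$ is a finite sum of squared moduli of holomorphic functions. Put $Z^\circ=\{z\in Z: f_j(z)>0\text{ for all }j\}$. Assume:*

1. *$f:Z\to[0,\kappa)^d$ is proper;*
2. *$Z^\circ$ is a complex submanifold of pure dimension $d$;*
3. *$Z$ has a smooth point $q$, with holomorphic coordinates $u_1,\dots,u_d$ centred at $q$, near which $f_j=|u_j|^2g_j$ with $g_j$ smooth and positive.*

*Then $f(Z^\circ)=(0,\kappa)^d$.*

*Proof.* The map $f:Z^\circ\to(0,\kappa)^d$ is proper, so its image is closed. Suppose it is not onto. Then every compactly supported $d$-form $\theta$ on $(0,\kappa)^d$ is cohomologous, with compact supports, to a form supported off the image. Holomorphic $d$-forms $\beta$ on $Z^\circ$ are closed, so Stokes' theorem gives
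$$\int_{Z^\circ}\beta\wedge f^*\theta=0\qquad\text{for all such }\beta,\theta.\tag{2.1}$$

Let $\mathcal I$ be the ideal sheaf of the analytic set $Z\setminus Z^\circ$. The sheaf $\mathcal Hom(\mathcal I,\Omega_Z^d)$ on the Stein space $Z$ is coherent. Its stalk at $q$ is freely generated by $\bigwedge_j du_j/u_j$. By Cartan's Theorem A there is a holomorphic $d$-form $\beta_0$ on $Z^\circ$ which near $q$ equals $h\bigwedge_j du_j/u_j$, with $h$ holomorphic and $h(q)=1$.

The set $Z\cap f^{-1}(0)$ is compact and analytic, hence finite. Choose a polynomial $P$ equal to $1$ at $q$ and to $0$ at the other points of this set.

The functions $w_j=u_j\sqrt{g_j}$ form a smooth chart at $q$, in which $f_j=|w_j|^2$. Let $U_0$ be a small polydisc in this chart. Let $U_1$ be a neighbourhood of the other points of $Z\cap f^{-1}(0)$, disjoint from $U_0$, on which $|P|\le\frac12$. By properness we can fix $\theta$, with $\int\theta=1$, supported so near $0$ that $f^*\theta$ is supported in $U_0\cup U_1$ and the relevant fibres in $U_0$ are the full tori $\{|w_j|=\text{const}\}$.

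Since $\arg w_j=\arg u_j$, these tori are homologous to the standard torus in the punctured $u$-polydisc. Integration along fibres and Cauchy's formula give
$$\int_{U_0\cap Z^\circ}P^m\beta_0\wedge f^*\theta=\pm(2\pi i)^d\qquad\text{for every }m\ge0.$$
The integral over $U_1\cap Z^\circ$ tends to $0$ as $m\to\infty$. This contradicts (2.1). ∎

## 3. A bifurcation theorem

Let $T=(\mathbb C^*)^k$, with compact torus $T_c$ and Lie algebra $\mathfrak t=\mathbb C^k$. Let $V=\bigoplus_{i\ne j}V_{ij}$ be a finite-dimensional representation in which $\tau\in T$ acts on $V_{ij}$ by $\tau_i/\tau_j$. Assume $\dim V_{ij}=\dim V_{ji}$. Let $\mathcal G$ be the graph joining $i$ and $j$ when $V_{ij}\ne0$.

Choose bases. Regard each basis vector of $V_{ij}$ as an arrow $a:j\to i$, with coordinate $x_a$, and put $\|x\|=\max|x_a|$. The *support* of $x\in V$ is the set of arrows with $x_a\neq0$. Call $x$ *stable* if its support is a strongly connected directed graph on $\{1,\dots,k\}$.

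Let $\mathfrak p=\{t\in\mathbb C^k:t_1=0\}$. A holomorphic germ $\omega:(\mathfrak p\times V,0)\to V^*$ is a family of 1-forms $\sum_a\omega_a(t,x)\,dx_a$. Call it *admissible* if it is $T_c$-equivariant and
$$\omega(t,x)(\xi x)=0\qquad\text{for all }\xi\in\mathfrak t.\tag{3.1}$$

Equivariance gives $\omega(t,0)=0$. It also shows that the bilinear form $B_t=\partial_x\omega(t,0)$ pairs $V_{ij}$ only with $V_{ji}$. The quadratic part of (3.1) shows that $B_t$ is symmetric. Thus $B_t$ consists of one square matrix $B_e(t)$ for each edge $e=\{i,j\}$ of $\mathcal G$.

**Theorem 3.1.** *Let $\mathcal G$ be connected and let $\omega$ be admissible. Suppose that $B_0=0$ and that, for small $t$, the matrix $B_{\{i,j\}}(t)$ is invertible whenever $t_i\ne t_j$. Then every neighbourhood of $(0,0)$ contains a zero $(t,x)$ of $\omega$ with $x$ stable.*

*Proof.* Renumber the vertices other than $1$ so that each $j\ge2$ has a neighbour $j^-<j$. The edges $e_j=\{j^-,j\}$ form a spanning tree. Removing $e_j$ cuts the tree into two parts, and the part containing $j$ has only vertices $\ge j$.

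**Step 1: invariants.** For each simple oriented cycle $\gamma$ of arrows put $p_\gamma=\prod_{a\in\gamma}x_a$. Every invariant monomial is a product of these. Put $p=(p_\gamma)$ and $Y=p(V)$, and write $y=(y_\gamma)$ for the coordinates on the target. We have:

$$|p_\gamma(x)|\le\varepsilon^{\operatorname{length}\gamma}\text{ for all }\gamma\quad\Longrightarrow\quad\|\tau x\|\le\varepsilon\text{ for some }\tau\in T.\tag{3.2}$$

Indeed, give each arrow in the support the cost $\log(\varepsilon/|x_a|)$. No cycle has negative cost. Let $d_i$ be the least cost of a possibly empty path ending at $i$, and take $\tau_i=e^{d_i}$.

By (3.2), the constructible set $Y$ is closed in the classical topology, so it is algebraic. Stability of $x$ depends only on which $p_\gamma(x)$ are nonzero. Hence the stable points are the preimage of an open set $Y^s\subset Y$.

Given a stable $x$, choose in its support a spanning tree directed away from $1$. Let $\pi_i$ be the tree path from $1$ to $i$, and let $\pi_i'$ be a path in the support from $i$ to $1$. Write $x^\pi$ for the monomial of a path. For $a:j\to i$, the quotient
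$$\frac{x^{\pi_j}\,x_a\,x^{\pi_i'}}{x^{\pi_i}\,x^{\pi_i'}}$$
is a ratio of monomials in $p$. It is the $a$-coordinate of the unique point of $Tx$ whose tree coordinates equal $1$. This gives charts on $Y^s$. So $Y^s$ is smooth, and over it $p$ is a submersion whose fibres are the $T$-orbits.

For $a:j\to i$, each $x$-monomial in $\omega_a$ has the form $x^\pi p^\nu$, where $\pi$ is a simple path from $i$ to $j$. Choosing one such expression for each monomial, we get
$$\omega_a=\sum_\pi x^\pi g_{a,\pi}(t,p(x)).\tag{3.3}$$
The series $g_{a,\pi}$ converge near $0$ by Cauchy's estimates, since $\deg(x^\pi p^\nu)\le k(|\nu|+1)$. Formula (3.3) extends $\omega$, equivariantly for $T$, to all $(t,x)$ with $t$ and $p(x)$ small.

For constants $\eta=(\eta_\gamma)$ put
$$\omega^\eta=\omega+\sum_\gamma\eta_\gamma\,dp_\gamma .$$
This form is admissible. Its matrices are $B_e(t)+\eta_e$, where the entries of $\eta_e$ are the coefficients of the 2-cycles on $e$. In particular the matrices $\eta_e$ can be chosen freely.

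**Step 2: confinement.** Fix any sufficiently small $\delta>0$. We claim that for all sufficiently small $\varepsilon\in(0,1)$:

$$\text{if }|\eta|\le\varepsilon,\text{ then }\omega^\eta\text{ has no stable zero with }\delta/2\le|t|\le\delta\text{ and }\|x\|\le\varepsilon.\tag{3.4}$$

Fix $t^0$ in this shell. The set $J=\{i:t^0_i=0\}$ is nonempty and proper. Let $V_\perp$ be spanned by the arrows between $J$ and its complement, and let $x_\perp$ be the component of $x$ in $V_\perp$.

If $x_\perp=0$, then $x$ is fixed by the circle that scales the vertices in $J$. By equivariance, $\omega^\eta(t,x)$ then vanishes on $V_\perp$. Therefore
$$\omega^\eta(t,x)|_{V_\perp}=A(t,x,\eta)\,x_\perp$$
for a holomorphic matrix $A$. The matrix $A(t^0,0,0)=B_{t^0}|_{V_\perp}$ is invertible. So all zeros near $(t^0,0,0)$ have $x_\perp=0$ and are not stable. Compactness of the shell proves (3.4). Fix such an $\varepsilon$.

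**Step 3: the solution spaces.** For $2\le j\le k$ put
$$f_j(y)=\sum|y_\gamma|^2,$$
where the sum is over the cycles whose largest vertex is $j$. If all $f_j(p(x))>0$, then every vertex $j\geq 2$ lies on a cycle in the support together with a smaller vertex. So $x$ is stable.

Put $\kappa=\varepsilon^{2k}$ and define
$$\Omega=\{(t,y):|t|<\delta,\ f_j(y)<\kappa\text{ for all }j\},$$
$$Z_\eta^\circ=\{(t,p(x))\in\Omega:\ \omega^\eta(t,x)=0,\ f_j(p(x))>0\text{ for all }j\}.$$
The set $\Omega$ is a product of balls. Let $Z_\eta$ be the closure of $Z^\circ_\eta$ in $\Omega$.

At a stable point, $\omega^\eta=0$ is equivalent to the equations $x^\pi\omega^\eta_a=0$, where $\pi$ runs over simple paths with the same source and target as $a$. By (3.3), these are holomorphic equations in $(t,y)$. Thus $Z_\eta^\circ$ is a difference of two closed analytic sets, so $Z_\eta$ is analytic. Moreover $Z_\eta^\circ$ is exactly the part of $Z_\eta$ where all $f_j>0$.

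By (3.2) and (3.4), $Z_\eta\subset\{|t|\le\delta/2\}$ when $|\eta|\le\varepsilon$. Hence $f:Z_\eta\to[0,\kappa)^{k-1}$ is proper.

By admissibility, $\omega^\eta$ descends to a $t$-dependent section of $T^*Y^s$. The forms $dy_\gamma$ span every cotangent space of $Y^s$. By Sard's theorem the section is transverse to zero for almost all $\eta$. For these $\eta$, the set $Z^\circ_\eta$ is a submanifold of pure dimension $k-1$, or is empty.

This gives conditions 1 and 2 of Lemma 2.1. The next two steps give condition 3.

**Step 4: choice of the perturbation.** We claim that there are arbitrarily small $\eta$ for which some $t^*$ with $|t^*|<\delta$ has these properties:

- (i) each $B_{e_j}(t^*)+\eta_{e_j}$ has corank one;
- (ii) the functions $D_j(t)=\det(B_{e_j}(t)+\eta_{e_j})$, for $2\le j\le k$, are local coordinates at $t^*$;
- (iii) $B_e(t^*)+\eta_e$ is invertible for every other edge $e$.

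Let $\mathcal N_j$ be the manifold of corank-one matrices of the size of $B_{e_j}$. It has codimension one in the space of matrices. Consider
$$\Phi(t,N)=(N_j-B_{e_j}(t))_j,\qquad |t|<\delta,\quad N\in\prod_j\mathcal N_j .$$
Its source and target have the same dimension.

When $\eta=0$, the only common zero of the $D_j$ in $|t|\le\delta$ is $0$. For small $\eta$, their common zeros therefore form a compact analytic subset of the open ball, which is finite. Since $B_0=0$, it follows that $\Phi$ has finite fibres on the nonempty open set where $(t,N)$ is small.

By the constant rank theorem, $d\Phi$ is invertible at some arbitrarily small $(t^*,N)$. Setting $(\eta_{e_j})=\Phi(t^*,N)$ gives (i) and (ii). Small choices of the other $\eta_e$ give (iii), and the remaining coefficients play no role. This proves the claim.

By the implicit function theorem, the existence of such a $t^*$ is an open condition on $\eta$. So we may also require the transversality of Step 3.

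**Step 5: the structure at $q=(t^*,0)$.** Let $V'$ be the kernel of $\partial_x\omega^\eta(t^*,0)$. It consists of one line in $V_{jj^-}$ and one line in $V_{j^-j}$ for each $j\geq 2$. Call the corresponding coordinates $b_j,c_j$, and put $u_j=b_jc_j$.

Choose a $T$-invariant complement $V''$. The symmetric form $\partial_x\omega^\eta(t^*,0)$ is nondegenerate on $V''$. So near $(t^*,0)$ the equation $\omega^\eta(t,x'+x'')|_{V''}=0$ has a unique solution $x''=\psi(t,x')$, which is holomorphic and equivariant. The remaining equation is the vanishing of
$$\omega'(t,x')=\omega^\eta(t,x'+\psi(t,x'))|_{V'},$$
and $\omega'$ is again equivariant and satisfies (3.1).

The weights of the $b_j$ are linearly independent, because the $e_j$ form a tree. Equivariance therefore gives
$$\omega'=\sum_j\big(m_j(t,u)\,c_j\,db_j+m_j'(t,u)\,b_j\,dc_j\big).$$
By (3.1), $m_j=m'_j$. Thus
$$\omega'=\sum_j m_j(t,u)\,du_j .$$
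Here $m_j(t,0)$ is the Schur complement of the $V''$-block in $B_{e_j}(t)+\eta_{e_j}$, so it is a unit times $D_j(t)$. By (ii), the equations $m_2=\dots=m_k=0$ define a holomorphic graph $t=t(u)$.

The invariant function $p(x'+\psi(t,x'))$ is a holomorphic function $y(t,u)$. If $u_j=0$, we can evaluate it at a point with $b_j=c_j=0$. That point is fixed by the circle scaling one side of the cut at $e_j$, and hence so is $\psi(t,x')$. Consequently
$$u_j=0\quad\Longrightarrow\quad y_\gamma(t,u)=0\text{ for every cycle }\gamma\text{ crossing the cut at }e_j.\tag{3.5}$$
So a stable zero near $(t^*,0)$ has all $u_j\neq0$, and therefore satisfies $t=t(u)$. Conversely, every small $u$ gives a zero with $t=t(u)$.

Put $\iota(u)=\big(t(u),\,y(t(u),u)\big)$. Every cycle with largest vertex $j$ crosses the cut at $e_j$. By (3.5), $y_\gamma\circ\iota$ is divisible by $u_j$ for each such cycle. On the other hand, $u_j=b_jc_j$ is a linear combination of the $p_\gamma$ for the 2-cycles on $e_j$, and these cycles have largest vertex $j$.

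It follows that $\iota$ is an embedding and that $f_j\circ\iota=|u_j|^2g_j$ with $g_j$ smooth and positive.

By (3.2), every point of $Z_\eta^\circ$ near $q$ is represented by a stable zero near $(t^*,0)$. Hence, near $q$, the set $Z^\circ_\eta$ equals $\iota(\{u_2\cdots u_k\neq0\})$, and $Z_\eta$ is the image of $\iota$. This is condition 3.

**Step 6: removing the perturbation.** We can now apply Lemma 2.1 along a sequence $\eta_\nu\to0$. Together with (3.2), it gives zeros $(t_\nu,x_\nu)$ of $\omega^{\eta_\nu}$ such that
$$|t_\nu|\le\delta/2,\qquad\|x_\nu\|\le\varepsilon,\qquad f_j(p(x_\nu))=\kappa/2\ \text{ for all }j.$$
A subsequence converges to a zero $(t,x)$ of $\omega$ with all $f_j(p(x))=\kappa/2$. This $x$ is stable. Since $\delta$ and $\varepsilon$ can be arbitrarily small, the theorem follows. ∎

## 4. The deformation equations

We return to the setting of Theorem C. Put $\mathfrak g=\mathfrak{gl}_n=\bigoplus\mathfrak g_{ij}$ and $\mathfrak l=\bigoplus\mathfrak g_{ii}$. View $T$ and $\mathfrak t$ as block scalar matrices, acting by conjugation and by brackets. All spaces of homomorphisms below are germs at $\rho$.

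### 4.1. A slice

By Heegaard splitting, $M$ is the union of a handlebody $H$ of genus $g$ and a copy of $\partial M\times[0,1]$ with $g-1$ one-handles attached. Choose standard generators $r_1,s_1,\dots,r_{g-1},s_{g-1},\mu,\ell$ of $\pi_1\partial H$. Here the $r_i$ bound the cocores of the one-handles, and $\mu,\ell$ give a basis of $\pi_1\partial M$ with $\mu$ as in (H2).

These elements generate the free group $F=\pi_1H$ of rank $g$. We have $\Gamma=F/\langle\!\langle r_1,\dots,r_{g-1}\rangle\!\rangle$. With $[a,b]=aba^{-1}b^{-1}$, the surface relation gives the identity
$$\prod_{i=1}^{g-1}[r_i,s_i]=[\ell,\mu]\qquad\text{in }F.\tag{4.1}$$

Identify the tangent space of $\operatorname{Hom}(F,\mathrm{GL}_n)$ at $\rho$ with $Z^1(F;\mathfrak g)$ by $z(w)=\dot\sigma(w)\rho(w)^{-1}$. Let
$$S=\{\sigma\in\operatorname{Hom}(F,\mathrm{GL}_n):\sigma(\mu)\text{ is block diagonal}\}.$$
By (H2), $\operatorname{Ad}\rho(\mu)-1$ is invertible on $\mathfrak g_{ij}$ for $i\ne j$. By the implicit function theorem, $S$ is smooth, and every $\sigma$ near $\rho$ can be conjugated into $S$ by a matrix near $1$.

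Put $E=\mathfrak g^{g-1}$ and define
$$R:S\to E,\qquad R(\sigma)=(R_i)_i=(\log\sigma(r_i))_i .$$
Its zeros are the representations of $\Gamma$ in $S$. The kernel of $dR$ at $\rho$ is $V_0\oplus V$, where
$$V_0=Z^1(\Gamma;\mathfrak l),\qquad V=\bigoplus_{i\neq j}V_{ij},$$
$$V_{ij}=\{z\in Z^1(\Gamma;\mathfrak g_{ij}):z(\mu)=0\}\cong H^1(\Gamma;\mathfrak g_{ij}).\tag{4.2}$$

Choose a $T$-invariant complement $W$ to $\operatorname{im}dR$ in $E$. Decompose it by weights as $W=W_0\oplus W'$, with $W'=\bigoplus_{i\neq j}W_{ij}$.

For $i\neq j$, the $(i,j)$ weight spaces of $T_\rho S$ and $E$ both have dimension $(g-1)n_in_j$. Their zero weight spaces have dimensions $g\dim\mathfrak l$ and $(g-1)\dim\mathfrak l$. Using (H1) and Schur's lemma, we get
$$\dim W_{ij}=\dim V_{ij},\qquad\dim W_0=\dim V_0-\dim\mathfrak l=n-k.\tag{4.3}$$

The germ $\mathcal K=R^{-1}(W)$ is smooth, with tangent space $V_0\oplus V$. This is the usual Kuranishi reduction. On $\mathcal K$ write $R=(R^0,R')\in W_0\oplus W'$.

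To put coordinates on $\mathcal K$, take free generators $\gamma_m$ of $F$ and the chart
$$\sigma\mapsto\big(\log(\sigma(\gamma_m)\rho(\gamma_m)^{-1})\big)_m\in\mathfrak g^g=Z^1(F;\mathfrak g).$$
Compose it with a $T$-equivariant linear projection onto $V_0\oplus V$. This gives equivariant coordinates $(v,x)\in V_0\oplus V$ on $\mathcal K$. In particular, $\sigma\in\mathcal K$ commutes with $\xi\in\mathfrak t$ if and only if $\xi x=0$.

**Lemma 4.1.** *If $\sigma=(v,x)\in\mathcal K$ is near $\rho$ and $x$ is stable, then $\sigma$ is irreducible.*

*Proof.* Let $U$ be an invariant subspace. By (H2), the block projections are polynomials in $\sigma(\mu)$. So $U=\bigoplus U_i$ with $U_i\subset\mathbb C^{n_i}$.

By Burnside's theorem, finitely many matrices $\rho_i(w)$ span $\operatorname{End}\mathbb C^{n_i}$. The $(i,i)$ blocks of the corresponding $\sigma(w)$ still span it, and they preserve $U_i$. Hence $U=\bigoplus_{i\in J}\mathbb C^{n_i}$ for some set $J$.

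The logarithms in the chart preserve $U$. So $x$ has zero component in $V_{ij}$ for $j\in J$ and $i\notin J$. Thus no arrow in the support of $x$ leaves $J$, and stability forces $U=0$ or $U=\mathbb C^n$. ∎

### 4.2. An identity among the equations

**Lemma 4.2.** *There are equivariant holomorphic maps $\Sigma_\xi:S\to E^*$, linear in $\xi\in\mathfrak t$, with these properties:*

1. *$\Sigma_\xi(\sigma)(R(\sigma))=0$;*
2. *$\Sigma_\xi(\sigma)=0$ if $\sigma$ commutes with $\xi$;*
3. *for $z\in V$ we have $d\Sigma_\xi(z)|_{W'}=\Lambda(\xi z)$, where $\Lambda:V\to(W')^*$ is an equivariant isomorphism independent of $\xi$.*

*Proof.* For $A$ near $\rho(\mu)$, let $\Pi_j(A)$ be the spectral projection for the eigenvalues near those of $\rho_j(\mu)$. Put
$$h_\xi(A)=\sum_j\xi_j\log\det\big(A|_{\operatorname{im}\Pi_j(A)}\big),$$
with fixed local branches of the logarithm. This holomorphic function depends only on the eigenvalues of $A$. Its differential is
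$$dh_\xi=\operatorname{tr}\Big(\sum_j\xi_j\Pi_j(A)\,dA\,A^{-1}\Big).$$

For $\sigma\in S$ and $0\le\theta\le1$ put
$$a_i=e^{\theta R_i},\qquad b_i=\sigma(s_i),\qquad C_i=\prod_{m\le i}[a_m,b_m],$$
$$A(\theta)=C_{g-1}\,\sigma(\mu),\qquad\Xi=\sum_j\xi_j\Pi_j(A(\theta)).$$
For $X=(X_i)\in E$ define
$$\Sigma_\xi(\sigma)(X)=\int_0^1\sum_i\operatorname{tr}\Big(\Xi\cdot\operatorname{Ad}(C_{i-1})\big(X_i-\operatorname{Ad}(a_ib_i)X_i\big)\Big)\,d\theta .$$
This is holomorphic, equivariant and linear in $\xi$.

*Property 1.* Direct differentiation gives
$$\Big(\frac{d}{d\theta}[a_i,b_i]\Big)[a_i,b_i]^{-1}=R_i-\operatorname{Ad}(a_ib_i)R_i .$$
Hence $\Sigma_\xi(\sigma)(R(\sigma))=h_\xi(A(1))-h_\xi(A(0))$. By (4.1), $A(1)=\sigma(\ell)A(0)\sigma(\ell)^{-1}$, so this difference is zero.

*Property 2.* If $\sigma$ commutes with $\xi$, so do $a_i$, $b_i$, $C_i$ and $A(\theta)$. Thus $A(\theta)$ preserves each eigenspace of $\xi$, and its restriction there is close to that of $\rho(\mu)$. It follows that $\Xi=\xi$. Every trace in the integrand then vanishes.

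*Property 3.* Move along a curve in $S$ tangent to $z\in V$. To first order, $a_i=C_i=1$ and $A(\theta)=\sigma(\mu)$. Since $\sigma(\mu)$ is block diagonal, also $\Xi=\xi$ to first order. Only the variation of the $b_i$ contributes, and we obtain
$$d\Sigma_\xi(z)=\tilde\Lambda(\xi z),\qquad\tilde\Lambda(z)(X)=-\sum_i\operatorname{tr}\big(z(s_i)\cdot\operatorname{Ad}\rho(s_i)X_i\big).$$

The map $\tilde\Lambda:V\to E^*$ is injective. Indeed, if $\tilde\Lambda(z)=0$, then $z$ vanishes on all $s_i$. It also vanishes on all $r_i$ and on $\mu$. Since $\mu$ and $\ell$ commute in $\Gamma$, we have $(\mu-1)z(\ell)=(\ell-1)z(\mu)=0$, so $z(\ell)=0$ by (H2). These elements generate $F$, so $z=0$.

The quadratic part of property 1 is $d\Sigma_\xi(w)(dR(w))=0$ for $w\in T_\rho S$. Polarizing and using $dR(z)=0$ shows that $\tilde\Lambda(\xi z)$ kills $\operatorname{im}dR$. Any $\xi$ with distinct entries acts invertibly on $V$, so all of $\tilde\Lambda(V)$ kills $\operatorname{im}dR$. It kills $W_0$ by weights.

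Restriction to $W'$ therefore gives an injection $\Lambda:V\to(W')^*$. By (4.3), it is an isomorphism. ∎

Since $\Lambda$ maps $V_{ij}$ onto $W_{ji}^*$, we also get $\dim V_{ij}=\dim V_{ji}$.

### 4.3. The equations of weight zero are redundant

For Theorems A and B we have $n=k$, so $W_0=0$ and the next lemma is trivial.

**Lemma 4.3.** *On $\mathcal K$ we have $R^0=N\,R'$, for an equivariant holomorphic map $N:\mathcal K\to\operatorname{Hom}(W',W_0)$ with $N(\rho)=0$.*

*Proof.* Let $\mathfrak z\subset\mathfrak g$ be the centralizer of $\rho(\pi_1\partial M)$. By (H2), $\mathfrak z=H^0(\partial M;\mathfrak l)$. The module $\mathfrak l$ is self-dual. By Poincaré duality, the image of $H^1(M;\mathfrak l)$ in $H^1(\partial M;\mathfrak l)$ has dimension
$$\tfrac12\dim H^1(\partial M;\mathfrak l)=\dim\mathfrak z.$$
So $\dim\mathfrak z\le n$ by (H1).

Consider $c(A,B)=\log[A,B]$ near $(\rho(\ell),\rho(\mu))$. The image of its differential there is $\mathfrak z^\perp$, for the trace form. Let $\mathfrak c$ be a complement to $\mathfrak z^\perp$. Then $c^{-1}(\mathfrak c)$ is smooth of dimension $n^2+\dim\mathfrak z$, and it contains $c^{-1}(0)$.

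The variety of commuting pairs of $n\times n$ matrices is irreducible of dimension $n^2+n$ [Ge]. Hence $\dim\mathfrak z=n$, and $c$ vanishes on $c^{-1}(\mathfrak c)$. The ideal $(c)$ generated by the entries of $c$ is therefore generated by part of a coordinate system.

For $\zeta\in\mathfrak z$, the function $\operatorname{tr}(\zeta c)$ lies in $(c)$ and has zero differential. So it lies in $\mathfrak m\cdot(c)$, where $\mathfrak m$ denotes the maximal ideal of the local ring in question.

Let $I$ be the ideal generated by the entries of $R$ on $S$. By (4.1),
$$c(\sigma(\ell),\sigma(\mu))\equiv\sum_i\big(R_i-\operatorname{Ad}\rho(s_i)R_i\big)\pmod{\mathfrak mI}.$$
Thus the functional
$$\nu_\zeta(X)=\sum_i\operatorname{tr}\big(\zeta\,(X_i-\operatorname{Ad}\rho(s_i)X_i)\big)$$
satisfies $\nu_\zeta(R)\in\mathfrak mI$. In particular it kills $\operatorname{im}dR$. It kills $W'$ by weights.

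Moreover, $\nu_\zeta=0$ exactly when $\zeta$ also commutes with every $\rho(s_i)$. This means that $\zeta$ commutes with $\rho(\Gamma)$, that is, $\zeta\in\mathfrak t$. So the $\nu_\zeta$ span a subspace of $W_0^*$ of dimension $n-k$. By (4.3), this is all of $W_0^*$.

On $\mathcal K$, the entries of $R^0$ therefore lie in $\mathfrak mI$. By Nakayama's lemma, the entries of $R'$ generate $I$ there. Write $R^0=NR'$ and average $N$ over $T_c$. Then $N(\rho)=0$ by weights. ∎

### 4.4. The normal form

**Proposition 4.4.** *There is a $T_c$-equivariant holomorphic map $\omega:\mathcal K\to V^*$ such that $\omega(v,x)(\xi x)=0$ for all $\xi\in\mathfrak t$, and whose entries generate the same ideal on $\mathcal K$ as the entries of $R$.*

*Proof.* Define $\Sigma'_\xi:\mathcal K\to(W')^*$ by $\Sigma_\xi'(w)=\Sigma_\xi(Nw+w)$. By Lemmas 4.2 and 4.3:

- $\Sigma'_\xi(R')=0$;
- $\Sigma'_\xi(v,x)=0$ whenever $\xi x=0$;
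- the derivative of $\Sigma'_\xi$ at the origin along $V$ is $x\mapsto\Lambda(\xi x)$.

We claim that
$$\Sigma'_\xi(v,x)=Q(v,x)(\xi x)\tag{4.4}$$
for a holomorphic map $Q:\mathcal K\to\operatorname{Hom}(V,(W')^*)$ that is independent of $\xi$.

Expand $\Sigma_\xi'=\sum c_{\beta,m}(\xi)\,v^\beta x^m$. For $a:j\to i$ put $\chi_a(\xi)=\xi_i-\xi_j$, so that $(\xi x)_a=\chi_a(\xi)x_a$.

Suppose $\chi_a(\xi)=0$ for all $a$ with $m_a>0$. Then $\Sigma'_\xi$ vanishes whenever $x$ is supported on those arrows, so $c_{\beta,m}(\xi)=0$. By linear algebra,
$$c_{\beta,m}(\xi)=\sum_{a:\,m_a>0}\chi_a(\xi)\,c_{\beta,m,a}.$$
Only finitely many supports occur. So we can arrange $\|c_{\beta,m,a}\|\le C\|c_{\beta,m}\|$ with a uniform constant $C$.

Let $Q$ send the basis vector $a$ to the convergent series
$$\sum_{\beta,\ m:\,m_a>0}c_{\beta,m,a}\,v^\beta x^m/x_a .$$
This proves (4.4). Averaging over $T_c$ makes $Q$ equivariant and preserves (4.4).

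Comparing linear terms gives $Q(0)=\Lambda$, so $Q$ is invertible near the origin. Define
$$\omega(v,x)(z)=\big(Q(v,x)z\big)\big(R'(v,x)\big).$$
Then $\omega(v,x)(\xi x)=\Sigma'_\xi(R')=0$. The entries of $\omega$ generate the same ideal as those of $R'$, and hence, by Lemma 4.3, as those of $R$. ∎

## 5. Proofs of the main theorems

**Proof of Theorem C.** By (4.2), the graph attached to $V$ is $\mathcal G(\rho)$.

Suppose it is disconnected. Let $\xi\in\mathfrak t$ be the indicator function of one component. Then $\xi V=0$, so every point of $\mathcal K$ commutes with the nonscalar matrix $\xi$. Every representation of $\Gamma$ near $\rho$ is conjugate to a point of $\mathcal K$, and so is reducible.

Suppose now that the graph is connected. For small $t\in\mathfrak p$ put
$$\rho^t=\bigoplus_i e^{t_i\varphi}\rho_i .$$
This is a point of $\mathcal K$ fixed by $T$, so its coordinates are $(v(t),0)$ with $v$ holomorphic. By Proposition 4.4, the form $\omega(v(t),x)$ is admissible.

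By the same proposition, $d\omega$ and $dR$ have the same kernel at $\rho^t$. Applying the computation (4.2) at $\rho^t$, we obtain
$$\ker(B_t|_{V_{ij}})\cong H^1\big(\Gamma;\mathfrak g_{ij}\otimes e^{(t_i-t_j)\varphi}\big).$$
Thus $B_0=0$. By (H3), the matrix $B_{\{i,j\}}(t)$ is invertible when $t$ is small and $t_i\neq t_j$.

Theorem 3.1 now gives zeros $(v(t),x)$ of $\omega$, arbitrarily near the origin, with $x$ stable. They are representations of $\Gamma$ by Proposition 4.4. They are irreducible by Lemma 4.1.

Finally, suppose $\det\rho=1$. For $\sigma$ near $\rho$, the character $\det\sigma$ is near the trivial character. It therefore has an $n$-th root near the trivial character. Dividing $\sigma$ by this root gives an irreducible $\mathrm{SL}_n(\mathbb C)$-representation near $\rho$. ∎

**Proof of Theorem B.** Apply Theorem C to the knot exterior, with $\rho_i=\lambda_i^\varphi$. Condition (H1) holds because $H^1(\Gamma;\mathbb C)=\mathbb C$. Condition (H2) holds for the meridian.

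For $\alpha\neq1$, the group $H^1(\Gamma;\alpha^\varphi)$ is nonzero exactly when $\Delta_K(\alpha)=0$ [Bu, dR]. Since $\Delta_K\neq0$, this gives (H3). It also identifies $\mathcal G(\rho_D)$ with the graph in the statement. ∎

**Proof of Theorem A.** For $\lambda\ne\pm1$ this is Theorem B with $n=2$.

If $\lambda=\pm1$, then $\Delta_K(\lambda^2)=\pm1\neq0$ and $\rho_D$ is central. The Zariski tangent space $Z^1(\Gamma;\mathfrak{sl}_2)$ at $\rho_D$ has dimension $3$. The representations factoring through $\varphi$ form a smooth 3-dimensional subvariety through $\rho_D$, so they fill a neighbourhood of it. None of them is irreducible. ∎

## References

- [BC] J. Bellaïche, G. Chenevier, *Families of Galois representations and Selmer groups*, Astérisque 324 (2009).
- [Be] J. Bellaïche, *À propos d'un lemme de Ribet*, Rend. Sem. Mat. Univ. Padova 109 (2003).
- [BH1] L. Ben Abdelghani, M. Heusener, *Irreducible representations of knot groups into SL(n,C)*, arXiv:1502.03999.
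- [BH2] L. Ben Abdelghani, M. Heusener, *On the local structure of the SL(n,C)-representation variety of knot groups*, arXiv:2404.09548.
- [BHJ] L. Ben Abdelghani, M. Heusener, H. Jebali, *Deformations of metabelian representations of knot groups into SL(3,C)*, arXiv:0710.3511.
- [Bu] G. Burde, *Darstellungen von Knotengruppen*, Math. Ann. 173 (1967).
- [dR] G. de Rham, *Introduction aux polynômes d'un nœud*, Enseign. Math. 13 (1967).
- [FK] C. Frohman, E. Klassen, *Deforming representations of knot groups in SU(2)*, Comment. Math. Helv. 66 (1991).
- [Ge] M. Gerstenhaber, *On dominance and varieties of commuting matrices*, Ann. of Math. 73 (1961).
- [He] C. Herald, *Existence of irreducible representations for knot complements with nonconstant equivariant signature*, Math. Ann. 309 (1997).
- [HK] M. Heusener, J. Kroll, *Deforming abelian SU(2)-representations of knot groups*, Comment. Math. Helv. 73 (1998).
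- [HM] M. Heusener, O. Medjerab, *Deformations of reducible representations of knot groups into SL(n,C)*, arXiv:1402.4294.
- [HP1] M. Heusener, J. Porti, *Deformations of reducible representations of 3-manifold groups into PSL₂(C)*, Algebr. Geom. Topol. 5 (2005).
- [HP2] M. Heusener, J. Porti, *Representations of knot groups into SLₙ(C) and twisted Alexander polynomials*, Pacific J. Math. 277 (2015).
- [HPS] M. Heusener, J. Porti, E. Suárez Peiró, *Deformations of reducible representations of 3-manifold groups into SL₂(C)*, J. Reine Angew. Math. 530 (2001).
- [Hu] X. Huang, *On deformation rings of residual Galois representations with three Jordan–Hölder factors and modularity*, arXiv preprint, August 2023.
- [Li] Y. Liu, *Deforming abelian elliptic SL(2,R)-representations of knot groups*, arXiv:2510.19748.
- [Sh] D. Shors, *Deforming reducible representations of knot groups in SL₂(C)*, Ph.D. thesis, UCLA, 1991.
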